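# Infinite-time blow-up for the three-dimensional critical heat equation: every point, several points, and rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ageno and del Pino constructed positive solutions of $u_t=\Delta u+u^5$ in a smooth bounded domain $\Omega\subset\mathbb R^3$ that blow up in infinite time at a point $q$, provided $3\gamma(q)<\lambda_1$. We remove this hypothesis. We also construct solutions blowing up at any $k$ points whose Green–Robin matrix is positive definite, and we exclude such solutions when this matrix has a negative eigenvalue. Finally, we show that every unbounded positive global solution with limit energy below that of two bubbles concentrates at one interior point $q$ and satisfies $\|u(t)\|_\infty\sim Ce^{\gamma(q)t}$.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain with first Dirichlet eigenvalue $\lambda_1$. We study positive solutions of
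$$u_t=\Delta u+u^5\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
The problem is locally well posed in $H^1_0(\Omega)\cap C(\overline\Omega)$. Solutions are smooth on $\overline\Omega$ for $t>0$ and continue as long as they stay bounded. The energy $E(u)=\int(\frac12|\nabla u|^2-\frac16u^6)$ satisfies $\frac{d}{dt}E=-\|u_t\|_2^2$, and $E\ge0$ along global solutions [16]. Put
$$W(y)=\frac{3^{1/4}}{(1+|y|^2)^{1/2}},\qquad U_{\mu,\xi}(x)=\mu^{-1/2}W\Big(\frac{x-\xi}{\mu}\Big),$$
$$c_*=\int_{\mathbb R^3} W^5=4\pi\,3^{1/4},\qquad E_0=\frac13\int_{\mathbb R^3} W^6 .$$

Let $q=(q_1,\dots,q_k)$ consist of distinct points of $\Omega$. A global solution *bubbles at $q$* if there are $\mu_j(t)\to0$ and $\xi_j(t)\to q_j$ with
$$\Big\|u(t)-\sum_{j=1}^kU_{\mu_j(t),\xi_j(t)}\Big\|_{H^1(\Omega)}\to0\qquad(t\to\infty).$$
It *bubbles at $q$ along a sequence* if this holds along some sequence $t_n\to\infty$.

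### The exponent $\gamma(q)$

For $\gamma<\lambda_1$, let $G_\gamma(x,y)=\frac1{4\pi|x-y|}-H_\gamma(x,y)$ be the Dirichlet Green function of $-\Delta-\gamma$. (The functions in [1] are $c_*$ times ours.) Define the symmetric matrix
$$M_\gamma(q)_{jj}=H_\gamma(q_j,q_j),\qquad M_\gamma(q)_{ij}=-G_\gamma(q_i,q_j)\quad(i\ne j).$$
By the resolvent identity, $-\partial_\gamma M_\gamma$ is the Gram matrix in $L^2$ of the linearly independent functions $G_\gamma(\cdot,q_j)$. So the least eigenvalue of $M_\gamma$ is strictly decreasing in $\gamma$. It tends to $-\infty$ as $\gamma\uparrow\lambda_1$, by the eigenfunction expansion. It tends to $+\infty$ as $\gamma\to-\infty$, because $0<G_\gamma\le e^{-\sqrt{|\gamma|}|x-y|}/(4\pi|x-y|)$ for $\gamma<0$.

Let $\gamma(q)\in(-\infty,\lambda_1)$ be its unique zero. By the Perron–Frobenius theorem, $\ker M_{\gamma(q)}(q)$ is spanned by a vector $\nu$ with positive entries. Moreover,
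$$\gamma(q)>0\iff M_0(q)\text{ is positive definite}.$$
For $k=1$ this holds at every point, and $\gamma(q)$ is the number defined in [1]. For any $k$, it holds when the $q_j$ are sufficiently close to $k$ distinct boundary points.

### Previous results

Galaktionov and King [8] obtained $\log\|u(t)\|_\infty\sim\pi^2t/4$ for radial threshold solutions in the unit ball. In dimensions $n\ge5$, Cortázar, del Pino and Musso [6] constructed solutions bubbling at $k$ points when $M_0(q)$ is positive definite.

For general three-dimensional domains, the best result I know is that of Ageno and del Pino [1]. **If $k=1$ and $3\gamma(q)<\lambda_1$**, there is a positive solution bubbling at $q$, with $\log(1/\mu)\sim2\gamma(q)t$ and $\xi-q=O(\mu)$. This hypothesis fails near the boundary of every domain. The authors note that it may fail everywhere in thin domains, and that it obstructs a multi-point construction.

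Classification results without symmetry are known on $\mathbb R^n$ for $n\ge7$ [5, 11]. For radial solutions on $\mathbb R^n$ with $n=3,4,5$, T. Kim [12] excludes bubble towers, without determining rates.

### New results

**Theorem 1 (existence).** *Let $k\ge1$ and let $M_0(q)$ be positive definite. Then (1.1) has a positive global solution, with initial datum in $C^\infty(\overline\Omega)$, that bubbles at $q$ and satisfies (1.2)–(1.3) below. In particular, for $k=1$ this holds at every point of every smooth bounded domain.*

**Theorem 2 (rigidity).** *Let $u$ be a positive global solution and write $\gamma=\gamma(q)$.*

*(a) Suppose $\gamma>0$ and $u$ bubbles at $q$ along a sequence. Then $u$ bubbles at $q$. There are constants $A,\kappa>0$ and smooth parameters such that, as $t\to\infty$,*
$$\mu_j(t)=A\nu_j^2e^{-2\gamma t}\big(1+O(e^{-\kappa t})\big),\qquad \xi_j(t)=q_j+O(e^{-2\gamma t}),\tag{1.2}$$
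$$\Big\|u(t)-\sum_{j}\Big(U_{\mu_j,\xi_j}-c_*\mu_j^{1/2}H_\gamma(\cdot,q_j)\Big)\Big\|_{L^\infty(\Omega)}=O(e^{-(\gamma+\kappa)t}).\tag{1.3}$$

*(b) If $\gamma<0$, that is, if $M_0(q)$ has a negative eigenvalue, then $u$ does not bubble at $q$.*

**Theorem 3 (classification below two bubbles).** *Every unbounded positive global solution with $\lim_{t\to\infty}E(u(t))<2E_0$ bubbles at a single interior point $q$. It therefore satisfies (1.2)–(1.3) with $k=1$, and $e^{-\gamma(q)t}\|u(t)\|_\infty$ has a finite positive limit.*

We do not treat the borderline case $\gamma(q)=0$, which requires $k\ge2$. At energies $\ge2E_0$ we do not treat colliding bubbles, boundary concentration or nonzero weak limits.

### Method

We do not use gluing. At each time we read (1.1) as the elliptic equation $-\Delta u-u^5=f$, with $f=-u_t\in L^2$. Lemma 1 shows that near a sum of bubbles, $u$ equals $Kf$ up to a small error. Here $K$ is the inverse of a Laplacian with point interactions (cf. [2]), and its top eigenvalue is $1/\gamma(q)$ when $\gamma(q)>0$. We need only some spectral gap for $K$, not one of a prescribed size. This is why no condition like $3\gamma<\lambda_1$ appears.

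Several tools come from elsewhere. Projected bubbles and their energy expansion go back to [3, 17], and $M_\gamma$ appears in the Brezis–Nirenberg problem [13, 15]. We combine modulation with energy estimates as in [5, 11]. We use a Łojasiewicz inequality near bubbles in the spirit of [14], and we track centres by a local energy identity, as is done for vortices in [10].

## 2. Set-up

Write $G,H,M$ for $G_0,H_0,M_0$, and $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing. The Dirichlet inverse $\mathcal G=(-\Delta)^{-1}$ is bounded from $L^2$ to $C^{1/2}(\overline\Omega)$. Functions in $H_0^1$ are extended by zero. Fix a smooth radial cut-off $0\le\chi\le1$, equal to $1$ on $B(0,\frac12)$ and supported in $B(0,1)$.

**The linearized operator.** We use the following standard facts about $L=-\Delta-5W^4$ [7, 17]. Its kernel in $\dot H^1(\mathbb R^3)$ is spanned by $Z_0=\frac12W+y\cdot\nabla W$ and $Z_l=\partial_lW$, $l=1,2,3$. It has exactly one negative eigenvalue $-\lambda_0$. The $L^2$-normalized eigenfunction $Y>0$ decays exponentially with its derivatives, $\langle Y,Z_l\rangle=0$, and $L\ge0$ on $Y^\perp$.

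The potential is a compact perturbation, and $(\langle Z_l,\chi Z_m\rangle)$ is a positive diagonal matrix. Hence, for some $c\in(0,1)$ and all $z\in\dot H^1$,
$$5\int W^4z^2\le(1-c)\|\nabla z\|_2^2+C\langle z,Y\rangle^2+C\sum_l\langle z,\chi Z_l\rangle^2 .\tag{2.1}$$

**Two settings.** For $\xi\in\Omega^k$, let $d=d(\xi)$ be the minimum of the numbers $\operatorname{dist}(\xi_j,\partial\Omega)$ and $\frac12|\xi_i-\xi_j|$, $i\neq j$. The centres will range over a set $\mathcal Q=\mathcal Q_1$ of one of two kinds.

* **(A)** $\mathcal Q_\theta=\{\xi:|\xi-q|<\theta r_0\}$, where $q$ is fixed and $0<r_0\le d(q)/1000$. Here $d\sim1$.
* **(B)** $k=1$ and $\mathcal Q_\theta=\Omega$ for all $\theta$. This setting is used only for Theorem 3.

Implicit constants depend only on $\Omega$ and $\mathcal Q$ unless stated otherwise. We call the setting *coercive* if $M(\xi)\ge c/d(\xi)$ on $\mathcal Q$. Setting (A) is coercive if $\gamma(q)>0$ and $r_0$ is small. Setting (B) is coercive, by comparison with the Green function of the complement of an exterior tangent ball.

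**Bubbles.** For $\xi\in\mathcal Q$ and $0<\mu_j<d$, set
$$U_j=U_{\mu_j,\xi_j},\qquad a_j=\int_{\mathbb R^3}U_j^5=c_*\mu_j^{1/2},\qquad PU_j=\mathcal G(U_j^5),\qquad \mathcal U=\sum_jPU_j .$$
Let $r(x)=\min_j|x-\xi_j|$. Partition $\Omega$ into cells $\Omega_j$ on which $r=|x-\xi_j|$. Then $B_j:=B(\xi_j,d)\subset\Omega_j$. The function $U_j-PU_j$ is harmonic, and the maximum principle gives
$$0\le PU_j\le U_j\le\frac{a_j}{4\pi|x-\xi_j|},\qquad U_j-PU_j=a_jH(\cdot,\xi_j)+O(a_j^5/d^3).\tag{2.2}$$
With interior gradient estimates, and $M=M(\xi)$, this yields
$$\begin{gathered}|\mathcal U-U_j|\lesssim\frac{|a|}{d+r}\ \text{ on }\Omega_j,\qquad|\nabla(\mathcal U-U_j)|\lesssim\frac{|a|}{d^2}\ \text{ on }B(\xi_j,\tfrac34d),\\ (\mathcal U-U_j)(\xi_j)=-(Ma)_j+O(|a|^5/d^3).\end{gathered}\tag{2.3}$$

For $u\in H_0^1$, define
$$v=u-\mathcal U,\qquad\sigma=\|\nabla v\|_2+|a|d^{-1/2},\qquad g=u-U_j\ \text{ on }\Omega_j .$$
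Note that $\mu_j\lesssim\sigma^2d$. We have $|g|\le|v|+C|a|/(d+r)$, and this majorant has $\dot H^1(\mathbb R^3)$ norm $O(\sigma)$. The Sobolev and Hardy inequalities and (2.3) give
$$\|g\|_6+\sup_x\Big\|\frac{g}{|\cdot-x|}\Big\|_2+\|\nabla g\|_{L^2(B(\xi_j,3d/4))}\lesssim\sigma .\tag{2.4}$$
For $\sigma\le1$, Cauchy–Schwarz then gives
$$\sup_x\int_{\Omega_j}\frac{U_j^3|g|+g^4}{|x-y|}\,dy\lesssim\sigma.\tag{2.5}$$

**Modulation.** Let $T_jh(y)=\mu_j^{1/2}h(\xi_j+\mu_jy)$. Fix a small $\delta>0$. Let $\mathcal N$ be the set of $u\in H_0^1$ admitting parameters $\mu$ and $\xi\in\mathcal Q$ with $\sigma<\delta$ and
$$\langle T_ju-W,\chi Z_l\rangle=0\qquad(1\le j\le k,\ 0\le l\le3).\tag{2.6}$$
For each $j$, these conditions involve only $(\mu_j,\xi_j)$. In units of $\mu_j$, their Jacobian is $(\langle Z_m,\chi Z_l\rangle)+O(\sigma)$. By the usual application of the implicit function theorem, $\mathcal N$ is open, the parameters are unique and smooth functions of $u\in\mathcal N$, and the following holds.

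**(M)** If some parameters $(\mu',\xi')$ with $\xi'\in\mathcal Q_{1/2}$, not necessarily satisfying (2.6), give a sufficiently small value $\sigma'$, then $u\in\mathcal N$. Moreover $\sigma\lesssim\sigma'$ and $|\mu_j-\mu_j'|+|\xi_j-\xi_j'|\lesssim\sigma'\mu_j'$.

In setting (A), bubbling at $q$ is therefore equivalent to having $u(t)\in\mathcal N$ for large $t$, with $\sigma\to0$ and $\xi\to q$.

For $u\in\mathcal N$, put
$$p_j=\langle T_ju-W,Y\rangle,\qquad\mathcal E=E(u)-kE_0 .$$
The function $T_j(\mathcal U-U_j)$ is bounded in $L^6$ and is $O(\sigma^2)$ on $B(0,d/\mu_j)$. Thus
$$\langle T_jv,Y\rangle=p_j+O(\sigma^2),\qquad\langle T_jv,\chi Z_l\rangle=O(\sigma^2),\qquad|p|\lesssim\sigma.\tag{2.7}$$
If also $u\in C^2(\overline\Omega)$, put
$$f=-\Delta u-u^5,\qquad F=\|f\|_2,\qquad F_*=F+|a|d^{-3/2}.$$
Along a solution, $f=-u_t$ and $\mathcal E'=-F^2$.

## 3. The elliptic estimate and the energy

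Let $\omega=(\mu_j+r)^{1/2}$ on $\Omega_j$. For a continuous function $h$, write $h(\xi)=(h(\xi_j))_j\in\mathbb R^k$.

**Lemma 1.** *If $\delta$ is small, every $u\in\mathcal N\cap C^2(\overline\Omega)$ satisfies*
$$|g|\lesssim F_*\,\omega,\tag{3.1}$$
$$|v-\mathcal Gf|\lesssim\sigma F_*(d+r)^{1/2},\qquad|(\mathcal Gf)(\xi)-Ma|\lesssim\sigma F_*d^{1/2}.\tag{3.2}$$
*In a coercive setting, $F_*\lesssim F$.*

*Proof.* Let $m=\sup|g|/\omega$ and $N=u^5-\sum_jU_j^5$. Then $v-\mathcal Gf=\mathcal GN$, and
$$|N|\lesssim U_j^4|g|+|g|^5+|a|^5(d+r)^{-5}\quad\text{on }\Omega_j.\tag{3.3}$$

In both settings, $\operatorname{dist}(x,\partial\Omega)\lesssim d+r(x)$. The classical bound [9]
$$G(x,y)\lesssim\frac1{|x-y|}\min\Big\{1,\frac{\operatorname{dist}(x,\partial\Omega)}{|x-y|}\Big\}$$
and the inequality $\omega(y)^2\le d+r(x)+|x-y|$ imply
$$\|G(x,\cdot)\|_2\lesssim(d+r(x))^{1/2},\qquad G(x,y)\,\omega(y)\lesssim\frac{(d+r(x))^{1/2}}{|x-y|}.\tag{3.4}$$

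Apply $\mathcal G$ to the three terms of (3.3). By scaling, the first contributes $O(m\max_j\mu_j^{1/2})$. By (3.4) and (2.5), the second contributes $O(m\sigma(d+r)^{1/2})$. The third contributes $O(|a|^5/d^3)$. Hence
$$|v-\mathcal Gf|\lesssim\sigma(m+F_*)(d+r)^{1/2},\qquad|g|\lesssim(F_*+\sigma m)(d+r)^{1/2}.\tag{3.5}$$

Suppose (3.1) fails for every $\delta$. Then there is a sequence, whose index we omit, with $\sigma\to0$ and $F_*/m\to0$. Choose $\bar x$ with $|g(\bar x)|\ge\frac12m\omega(\bar x)$. We may assume that $\bar x\in\Omega_j$ for a fixed $j$. Put $s=\omega(\bar x)^2$. By (3.5), $s=o(d+s)$, so $d/s\to\infty$. We may also assume $\theta:=\mu_j/s\to\theta_\infty\in[0,1]$.

Define
$$h(y)=\frac{g(\xi_j+sy)}{m\,s^{1/2}},\qquad|y|<d/s .$$
Then $|h|\le(\theta+|y|)^{1/2}$, and $|h|\ge\frac12$ at a point with $|y|=1-\theta$. Also
$$-\Delta h=5U_{\theta,0}^4h+Vh+\tilde f .$$
Here $\|\tilde f\|_2\le F/m\to0$, and $\sup_x\int|V(y)||x-y|^{-1}dy\to0$ by the scale-invariant bound (2.5). So the Newtonian potential of $Vh+\tilde f$, restricted to any fixed ball, tends to zero uniformly. By interior estimates, a subsequence of $h$ converges to some $h_\infty\not\equiv0$. The convergence is locally uniform on $\mathbb R^3$ if $\theta_\infty>0$, and on $\mathbb R^3\setminus\{0\}$ if $\theta_\infty=0$.

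If $\theta_\infty=0$, then $h_\infty$ is harmonic away from $0$ and $|h_\infty|\le|y|^{1/2}$. The singularity is removable, and Liouville's theorem gives $h_\infty=0$. This is a contradiction.

If $\theta_\infty>0$, a dilation of $h_\infty$ gives $z\not\equiv0$ with
$$Lz=0,\qquad |z|\lesssim(1+|y|)^{1/2},\qquad\langle z,\chi Z_l\rangle=0 .$$
We have $5W^4z\in L^1\cap L^\infty$, so its Newtonian potential $z_1$ lies in $\dot H^1\cap L^\infty$. By Liouville's theorem, $z=z_1+c_0$ with $c_0$ constant. The Newtonian potential of $5W^4Z_0$ is $Z_0$, so Fubini's theorem gives $\int5W^4Z_0z_1=\int5W^4Z_0z$. Therefore $c_0\int5W^4Z_0=0$. Since $\int5W^4Z_0=-c_*/2$, we get $c_0=0$. Thus $z$ lies in the $\dot H^1$ kernel of $L$, and the orthogonality conditions force $z=0$. This contradiction proves (3.1).

The first bound in (3.2) now follows from (3.5). For the second, evaluate the first at $\xi_j$ and use (2.3), together with $|g(\xi_j)|\lesssim F_*\mu_j^{1/2}\lesssim\sigma F_*d^{1/2}$.

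In a coercive setting, (3.2) and (3.4) give $|a|/d\lesssim|Ma|\lesssim(F+\sigma F_*)d^{1/2}$. Hence $F_*\lesssim F$. ∎

**Lemma 2.** *If $\delta$ is small, then on $\mathcal N$*
$$|\mathcal E|\lesssim\sigma^2,\qquad c\sigma^2\le\mathcal E+C|p|^2+C|a|^2/d.\tag{3.6}$$
*The last term can be omitted in a coercive setting. In setting (A), for $u\in\mathcal N\cap C^2(\overline\Omega)$,*
$$\sigma\lesssim F_*,\qquad2\mathcal E=\langle f,u\rangle+O(\sigma F_*^2).\tag{3.7}$$

*Proof.* We have
$$\tfrac12\|\nabla u\|_2^2=\tfrac12\|\nabla v\|_2^2+\sum_j\int_\Omega U_j^5(v+\tfrac12\mathcal U).$$
Replacing $\Omega$ by $\Omega_j$ in the $j$th integral costs $O((\mu_j/d)^{5/2})$. Put $R=\frac16\sum_j\int_{\Omega_j}(u^6-U_j^6-6U_j^5g)$. Then
$$E(u)=\tfrac12\|\nabla v\|_2^2+\sum_j\int_{\Omega_j}\Big(\tfrac13U_j^6-\tfrac12U_j^5(\mathcal U-U_j)\Big)-R+O(|a|^4/d^2).$$
By (2.3) and $\int U_j^5|x-\xi_j|\lesssim a_j\mu_j$, this becomes
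$$\mathcal E=\tfrac12\|\nabla v\|_2^2+\tfrac12a\cdot Ma-R+O(|a|^4/d^2).\tag{3.8}$$
Taylor's formula, (2.3), (2.4) and $\|U_j^4\|_{6/5}\lesssim a_j$ give
$$R=\tfrac52\sum_j\int U_j^4v^2+O(\sigma^3).$$

For small $\delta$ and all $v\in H_0^1$, we claim that
$$5\sum_j\int U_j^4v^2\le(1-\tfrac c2)\|\nabla v\|_2^2+C\sum_j\Big(\langle T_jv,Y\rangle^2+\sum_l\langle T_jv,\chi Z_l\rangle^2\Big),$$
with $c,C$ as in (2.1). Otherwise, take counterexamples with $\|\nabla v\|_2=1$ and $\mu_j/d\to0$. The balls $B_j$ are disjoint, so the weak limits $z_j$ of $T_jv$ satisfy $\sum_j\|\nabla z_j\|_2^2\le1$. All the other terms pass to the limit, contradicting (2.1).

The claim, (2.7) and (3.8) give (3.6). In a coercive setting, the term $a\cdot Ma\ge c|a|^2/d$ gives the improvement.

In setting (A), Lemma 1 gives $\|g\|_\infty+\|v\|_\infty\lesssim F_*$. Since $\int U_j^4+\int g^4\lesssim\sigma^2$, it follows that $|R|\lesssim\sigma^2F_*^2$ and $\|N\|_1\lesssim\sigma^2F_*$. Hence
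$$\|\nabla v\|_2^2=\langle f+N,v\rangle=\langle f,v\rangle+O(\sigma^2F_*^2),$$
and in particular $\sigma\lesssim F_*$. By (2.2) and scaling,
$$\|PU_j-a_jG(\cdot,\xi_j)\|_2\lesssim a_j^2.\tag{3.9}$$
So (3.2) gives $a\cdot Ma=\langle f,\mathcal U\rangle+O(\sigma F_*^2)$. Substituting in (3.8) proves (3.7). ∎

## 4. Staying near the bubbles

**Lemma 3.** *Let $u$ be a solution with $u(t)\in\mathcal N$ on $[t_1,t_2]$, and let $S=\max_{[t_1,t_2]}\sigma$. Then*
$$|\dot\mu_j|+|\dot\xi_j|\lesssim F,\tag{4.1}$$
$$|p(t)|^2\lesssim|p(s)|^2+S^4+\int_{t_1}^{t_2}F^2\qquad\text{for all }s,t\in[t_1,t_2].\tag{4.2}$$
*Let $d_1=d(\xi(t_1))$. If $|\xi(t)-\xi(t_1)|\le d_1/100$ on $[t_1,t_2]$, which is automatic in setting (A), then*
$$|\xi(t_2)-\xi(t_1)|\lesssim d_1\Big(\sigma(t_1)^2+\sigma(t_2)^2+\int_{t_1}^{t_2}F_*^2\Big).\tag{4.3}$$

*Proof.* For a fixed rapidly decaying function $h$,
$$\frac d{dt}\langle T_ju,h\rangle=\langle T_ju_t,h\rangle+\frac1{\mu_j}\Big\langle\dot\mu_j\big(\tfrac12+y\cdot\nabla\big)T_ju+\dot\xi_j\cdot\nabla T_ju,\,h\Big\rangle,$$
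and $\|T_ju_t\|_2=F/\mu_j$. Taking $h=\chi Z_l$ and using (2.6) gives (4.1). Taking $h=Y$ then gives $|\dot p_j|\lesssim F/\mu_j$.

On $B(0,d/\mu_j)$, the function $\tilde g=T_ju-W$ satisfies
$$L\tilde g=\mu_j^2T_jf+O(W^3\tilde g^2+|\tilde g|^5).$$
Test this with $\chi(\mu_jy/d)Y$. The cut-off errors are exponentially small in $d/\mu_j\gtrsim\sigma^{-2}$, so
$$|p_j|\le C\mu_jF+C_0\sigma^2 .$$
The function $(|p_j|-C_0S^2)_+^2$ therefore has derivative $O(\mu_jF\cdot F/\mu_j)=O(F^2)$. This proves (4.2).

For (4.3), fix $j$ and $l\in\{1,2,3\}$. Put $x_0=\xi_j(t_1)$ and
$$\varphi(x)=(x-x_0)_l\,\chi\Big(\frac{2(x-x_0)}{d_1}\Big),\qquad \mathsf e(u)=\tfrac12|\nabla u|^2-\tfrac16u^6,\qquad I(t)=\int\mathsf e(u)\varphi .$$
Two integrations by parts give
$$I'=-\int u_t^2\varphi+\int\big(D^2\varphi(\nabla u,\nabla u)-\mathsf e(u)\Delta\varphi\big).$$
Here $|\varphi|\le d_1$ and $|D^2\varphi|\lesssim1/d_1$. The Hessian is supported in the annulus $\mathcal A=\{d_1/4\le|x-x_0|\le d_1/2\}$.

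On the larger annulus $\mathcal A'=\{d_1/8\le|x-x_0|\le2d_1/3\}$, (3.1) gives $|u|\lesssim F_*d_1^{1/2}$. Hölder's inequality gives $\int_{\mathcal A'}u^4\lesssim d_1$. By Caccioppoli's inequality,
$$\int_{\mathcal A}(|\nabla u|^2+u^6)\lesssim\int_{\mathcal A'}\big(d_1^{-2}u^2+u^6+|fu|\big)\lesssim d_1^2F_*^2 .$$
Hence $|I'|\lesssim d_1F_*^2$.

On the other hand, expand $u=U_j+g$ and use (2.4):
$$I=\int\mathsf e(U_j)\varphi-\int g\,\nabla U_j\cdot\nabla\varphi+O(d_1\sigma^2)=E_0(\xi_j-x_0)_l+O(d_1\sigma^2).$$
For the first integral, we used that $\varphi$ is affine on $B(\xi_j,d_1/8)$, and that $\mathsf e(U_j)$ is radial about $\xi_j$, with integral $E_0$ and tail $O(\mu_j/d_1)$. For the second, we used $\|\nabla U_j\|_{L^{6/5}(B_j)}\lesssim a_jd^{1/2}$. Integrating $I'$ proves (4.3). ∎

**Lemma 4 (trapping).** *In a coercive setting, the following holds for all small $\eta>0$. Let $u$ be a solution on $[t_1,t_2]$ with*
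$$u(t_1)\in\mathcal N,\qquad\xi(t_1)\in\mathcal Q_{1/4},\qquad\sigma(t_1)\le\eta,\qquad E(u(t_2))\ge kE_0-\eta^2 .$$
*Then, throughout $[t_1,t_2]$,*
$$u(t)\in\mathcal N,\qquad\sigma(t)\lesssim\eta,\qquad|\xi(t)-\xi(t_1)|\lesssim\eta^2d(\xi(t_1)).$$

*Proof.* By (3.6) and the energy identity, $\mathcal E\le C\eta^2$ on $[t_1,t_2]$ and $\int_{t_1}^{t_2}F^2\lesssim\eta^2$.

Consider an interval $[t_1,t]$ on which $u\in\mathcal N$ and $|\xi-\xi(t_1)|\le d_1/100$. On it, (4.2) and the coercive form of (3.6) give $S^2\lesssim\eta^2+S^4$. Since $S<\delta$ is small, $S\lesssim\eta$. Then (4.3) and $F_*\lesssim F$ give $|\xi-\xi(t_1)|\lesssim\eta^2d_1$.

For small $\eta$, these bounds strictly improve the assumptions and keep $\xi$ in $\mathcal Q_{1/2}$. By (M) and continuity, the interval extends to $[t_1,t_2]$. ∎

## 5. The equation for $u_t$

In this section the setting is (A) and coercive, so $|g|\lesssim F\omega$.

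**Lemma 5.** *While a solution lies in $\mathcal N$ and $t>0$, there are $C^1$ functions $\psi_j(t)$ with $|\psi_j|\le F$ and*
$$(F^2)'\le C_1\sum_j\mu_j^{-2}\psi_j^2+C(1+F^2)F^2,\tag{5.1}$$
$$(\psi_j^2)'\ge\lambda_0\mu_j^{-2}\psi_j^2-C(1+F^2)F^2.\tag{5.2}$$

*Proof.* The function $w=u_t$ solves $w_t=\Delta w+5u^4w$ and vanishes on $\partial\Omega$. Fix smooth cut-offs with $\sum_{j=0}^k\chi_j^2=1$ such that, for $j\ge1$, $\chi_j=1$ on $B(q_j,d(q)/4)$ and $\operatorname{supp}\chi_j\subset B(q_j,d(q)/2)\subset B_j$. Define
$$Y_j=\mu_j^{-3/2}Y\big((x-\xi_j)/\mu_j\big),\qquad\psi_j=\langle w,\chi_jY_j\rangle .$$

*Proof of (5.2).* By (4.1), $\|\partial_tY_j\|_2\lesssim F/\mu_j$. Also $\|[\Delta,\chi_j]Y_j\|_2\lesssim1$, and
$$\|(u^4-U_j^4)\chi_jY_j\|_2\lesssim\big\|U_j^3+|g|^3\big\|_2\,\|gY_j\|_{L^\infty(B_j)}\lesssim F/\mu_j .$$
Therefore $\psi_j'=\lambda_0\mu_j^{-2}\psi_j+O((1+F)F/\mu_j)$. Young's inequality gives (5.2).

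*Proof of (5.1).* Let $Q(h)=\int(|\nabla h|^2-5u^4h^2)$. Then
$$\tfrac12(F^2)'=-Q(w)\le-\sum_{j=0}^kQ(\chi_jw)+CF^2 .$$
We have $Q(\chi_0w)\ge0$, since $\|u\|_{L^6(\operatorname{supp}\chi_0)}\lesssim\sigma$. Fix $j\ge1$, drop it from $\mu,\xi,U,\psi$, and put $\tilde w=\chi_jw$. It suffices to prove
$$Q(\tilde w)\ge-C\mu^{-2}\psi^2-C(1+F^2)F^2.\tag{5.3}$$

Let $\rho=\theta/(1+F)$, where $\theta\le\min\{1,d(q)/8\}$ is a small constant chosen below. If $\rho\le\mu$, then $u^4\lesssim\mu^{-2}+g^4$ on $B_j$ and (2.4) give $Q(\tilde w)\ge-C\rho^{-2}F^2$, which implies (5.3). Assume from now on that $\rho>\mu$.

Let $\tilde Z_l=T_j^{-1}Z_l$, so that $|\tilde Z_l|\lesssim U$. Decompose in $\dot H^1(\mathbb R^3)$:
$$\tilde w=\sum_{l=0}^3n_l\tilde Z_l+z,\qquad\langle T_jz,\chi Z_l\rangle=0 .$$
Then $\langle T_jz,Y\rangle=\psi/\mu$. The form $\int(|\nabla h|^2-5U^4h^2)$ takes the same value at $\tilde w$ and at $z$. Using (2.1) and $\|u^4-U^4\|_{L^{3/2}(B_j)}\lesssim\sigma$, we get
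$$Q(\tilde w)\ge\tfrac c2\|\nabla z\|_2^2-C\mu^{-2}\psi^2-C|n|^2\int_{B_j}(U^5|g|+U^2g^4).$$
Now $\int U^5\omega\lesssim\mu$ and $U^2\omega\lesssim\mu r^{-3/2}$. Also $\int|g|^3r^{-3/2}\le\|g/r\|_2^{3/2}\|g\|_6^{3/2}\lesssim1$. Since $|g|\lesssim F\omega$, it follows that
$$Q(\tilde w)\ge\tfrac c2\|\nabla z\|_2^2-C\mu^{-2}\psi^2-C\mu F|n|^2.\tag{5.4}$$

We claim that, with a constant independent of $\theta$,
$$\mu^{1/2}|n|\lesssim\rho^{-1/2}F+\rho^{1/2}\|\nabla z\|_2.\tag{5.5}$$
Let $\chi_\rho=\chi((x-\xi)/\rho)$. On its support, $\tilde w=w$. By parity,
$$n_l\langle\tilde Z_l,\chi_\rho\tilde Z_l\rangle=\langle w-z,\chi_\rho\tilde Z_l\rangle.$$

For $l=0$, we have $\langle\tilde Z_0,\chi_\rho\tilde Z_0\rangle\sim\mu\rho$ and $\|z\|_{L^2(B(\xi,\rho))}\lesssim\rho\|\nabla z\|_2$. Cauchy–Schwarz gives (5.5) for $n_0$.

For $l\ge1$, we have $\langle\tilde Z_l,\chi_\rho\tilde Z_l\rangle\sim\mu^2$ and $|\tilde Z_l|\lesssim\mu^{3/2}(\mu+r)^{-2}$. Hence
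$$|\langle z,\chi_\rho\tilde Z_l\rangle|\lesssim\mu^{3/2}\rho^{1/2}\|\nabla z\|_2 .$$
For the term with $w$, we use the equation $w=(\Delta+5U^4)g+O((U^3+|g|^3)g^2)$. Together with $(\Delta+5U^4)\tilde Z_l=0$ and $|g|\lesssim F\omega$, it gives
$$\begin{aligned}|\langle w,\chi_\rho\tilde Z_l\rangle|&\lesssim|\langle g,[\Delta,\chi_\rho]\tilde Z_l\rangle|+\|g^2\tilde Z_l\|_{L^2(B(\xi,\rho))}\\&\lesssim\mu^{3/2}\big(F\rho^{-1/2}+F^2\rho^{1/2}\big).\end{aligned}$$
Since $F\rho\le1$, this proves (5.5).

By (5.5), $\mu F|n|^2\lesssim F^3/\rho+\theta\|\nabla z\|_2^2$. For $\theta$ small, (5.4) now gives (5.3). ∎

**Lemma 6 (no finite-time collapse).** *A positive solution that lies in $\mathcal N$ on $[t_1,T)$, with $T<\infty$, extends beyond $T$.*

*Proof.* By (3.6), $\int^TF^2<\infty$. By (4.1), each $\mu_j$ has a limit at $T$. Let $J$ be the set of indices for which this limit is zero. Cauchy–Schwarz gives
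$$\mu_j(t)^2=o(T-t)\qquad(j\in J).$$

We first show that $F$ is bounded near $T$. Put
$$X=1+F^2,\qquad\Pi=\sum_{j\in J}\psi_j^2,\qquad D=\sum_{j\in J}\mu_j^{-2}\psi_j^2 .$$
By Lemma 5, with a constant $C_2$ depending on the solution,
$$X'\le C_1D+C_2X^2,\qquad\Pi'\ge\lambda_0D-C_2X^2 .$$
Choose $t_0$ so that $\epsilon=C_2\int_{t_0}^TX$ is small, and put $\Sigma(t)=X(t_0)+C_1\int_{t_0}^tD$. Gronwall's inequality gives $X\le2\Sigma$. Consequently
$$\Pi\ge\frac{\lambda_0}{C_1}\big(\Sigma-X(t_0)\big)-2\epsilon\Sigma .$$

Suppose $\Sigma\to\infty$. Then $\Pi\ge c\Sigma$ near $T$, and so, near $T$,
$$\Sigma'=C_1D\ge\frac{C_1\Pi}{\max_{j\in J}\mu_j^2}\ge\frac{\Sigma}{T-t}.$$
This gives $kF^2\ge\Pi\gtrsim(T-t)^{-1}$, contradicting $\int^TF^2<\infty$. Hence $\Sigma$ and $F$ are bounded.

Suppose $j\in J$. On the sphere $|x-\xi_j|=\mu_j^{1/3}$, (3.1) gives $u\lesssim\mu_j^{1/6}\to0$. But $u$ is a positive supersolution of the heat equation, so it is bounded below on compact subsets of $\Omega$ as $t\uparrow T$. Thus $J=\emptyset$. Now (3.1) shows that $u$ is bounded, so it extends. ∎

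**Lemma 7.** *If $u(t)\in\mathcal N$ for all large $t$ and $\mathcal E(t)\to0$, then $F(t)^2\lesssim\mathcal E(t-1)$ for large $t$.*

*Proof.* Since $\mathcal E(t-1)=\int_{t-1}^\infty F^2$, there are $t_1\in[t-1,t]$ and $t_2\in[t,t+1]$ with $F(t_i)^2\le\mathcal E(t-1)$. Integrate (5.2) over $[t_1,t_2]$, use $|\psi_j|\le F$, and insert the result in (5.1). This gives
$$\max_{[t_1,t_2]}F^2\lesssim F(t_1)^2+F(t_2)^2+\int_{t_1}^{t_2}(1+F^2)F^2\lesssim\mathcal E(t-1)\Big(1+\max_{[t_1,t_2]}F^2\Big).$$
For large $t$, the last term is absorbed. ∎

## 6. Proof of Theorem 2

We work in setting (A) centred at $q$, chosen coercive if $\gamma=\gamma(q)>0$. In this section constants may depend on $u$, and $t$ is large.

In case (a), $E(u(t))\downarrow kE_0$. Apply Lemma 4 from the times $t_n$, with $\eta=\sigma(t_n)\to0$. It shows that $u$ bubbles at $q$. In case (b), assume for contradiction that $u$ bubbles at $q$. In both cases,
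$$u(t)\in\mathcal N,\qquad\varepsilon(t):=\sigma+|\xi-q|^{1/2}\to0,\qquad\mathcal E(t)=\int_t^\infty F^2>0 .$$

**Step 1: the linear model.** Write $M=M(q)$ and $G^j=G(\cdot,q_j)$. By (3.2), (3.9) and the boundedness of $\mathcal G:L^2\to C^{1/2}$,
$$u=\mathcal Gf+\sum_ja_jG^j+O_{L^2}(\varepsilon F_*),\qquad(\mathcal Gf)(q)=Ma+O(\varepsilon F_*).\tag{6.1}$$

Let $\Phi=\sum_j\nu_jG_\gamma(\cdot,q_j)$, with $\nu$ scaled so that $\|\Phi\|_2=1$. By Hopf's lemma, $\Phi\gtrsim\operatorname{dist}(\cdot,\partial\Omega)$. The resolvent identity and $M_\gamma\nu=0$ give
$$\gamma\mathcal G\Phi=\Phi-\sum_j\nu_jG^j=\sum_j\nu_j(H-H_\gamma)(\cdot,q_j),\qquad\gamma(\mathcal G\Phi)(q)=M\nu.\tag{6.2}$$

Put $b(t)=\langle u,\Phi\rangle>0$. Since $u_t=-f$, (6.1) and (6.2) yield
$$b'+\gamma b=-\nu\cdot(\mathcal Gf)(q)+a\cdot M\nu+O(\varepsilon F_*)=O(\varepsilon F_*).\tag{6.3}$$
Also $b\le\|u\|_2\lesssim\|u\|_{5/2}\lesssim\sigma$, by (2.2).

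**Step 2: a Łojasiewicz inequality.** We claim that
$$F_*\lesssim F,\qquad\sigma^2\lesssim\mathcal E\lesssim F^2,\qquad|\xi-q|\lesssim\mathcal E.\tag{6.4}$$
The last bound follows from the others by letting $t_2\to\infty$ in (4.3).

Let $S(t)=\sup_{s\ge t}\sigma(s)$. Letting $s=t_2\to\infty$ in (4.2) and using (3.6), we get
$$S(t)^2\lesssim\mathcal E(t)+\sup_{s\ge t}|a(s)|^2.\tag{6.5}$$
If $\gamma>0$, the last term is absent. Then (6.4) follows from Lemmas 1 and 2.

Suppose $\gamma<0$. For $\max_j\mu_j\le\rho\le d/2$, positivity of $u$ and (2.4) give
$$b\gtrsim\int_{B(\xi_j,\rho)}u\ge ca_j\rho^2-C\sigma\rho^{5/2}.$$
Thus $|a|\lesssim\rho^{-2}b+\rho^{1/2}\sigma$. Fix $\rho$ small. By $\sigma\lesssim F_*$ and (6.5),
$$F_*\lesssim F+b,\qquad S(t)^2\lesssim\mathcal E(t)+\sup_{s\ge t}b(s)^2 .$$
Now (6.3) gives $b'\ge\frac{|\gamma|}2b-C\varepsilon F$. Since $b$ is bounded,
$$b(t)\lesssim\int_t^\infty e^{-|\gamma|(s-t)/2}\varepsilon F\,ds\lesssim\mathcal E(t)^{1/2}\sup_{s\ge t}\varepsilon(s).\tag{6.6}$$
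Hence $b^2=o(\mathcal E)$ and $S^2\lesssim\mathcal E$. From $\mathcal E\lesssim F_*^2\lesssim F^2+b^2$ we get $\mathcal E\lesssim F^2$, and then $F_*\lesssim F$. This proves (6.4) in both cases.

In particular, $\varepsilon\lesssim\mathcal E^{1/2}$. Therefore
$$\int_t^{t+1}\varepsilon F\lesssim\mathcal E(t),\qquad\int_t^\infty\varepsilon F^2\lesssim\mathcal E(t)^{3/2}.\tag{6.7}$$
Integrating (3.7), where $\langle f,u\rangle=-\frac12\frac d{dt}\|u\|_2^2$, gives
$$\mathcal E(t+1)\le\int_t^\infty\mathcal E\lesssim\|u(t)\|_2^2+\mathcal E(t)^{3/2}.\tag{6.8}$$

**Step 3: the leading coefficient is nonzero.** Let
$$\beta=\sup\{\beta':\mathcal E(t)=O(e^{-2\beta't})\}.$$
By (6.4), $\mathcal E'\le-c\mathcal E$, so $\beta>0$. Comparison with the heat equation gives $\mathcal E\gtrsim\|u\|_2^2\gtrsim e^{-2\lambda_1t}$, so $\beta\le\lambda_1$.

Since $\Phi^{-5/7}$ is integrable and $u>0$, Hölder's inequality gives
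$$\|u\|_2^2=\int(u\Phi)^{1/10}u^{19/10}\Phi^{-1/10}\le b^{1/10}\|u\|_{5/2}^{19/10}\Big(\int\Phi^{-5/7}\Big)^{7/50}\lesssim b^{1/10}\mathcal E^{19/20}.$$
If $b=O(e^{-\beta_1t})$ for some $\beta_1>\beta$, this inequality and (6.8) would contradict the definition of $\beta$. Hence
$$b\text{ is not }O(e^{-\beta_1t})\text{ for any }\beta_1>\beta.\tag{6.9}$$

If $\gamma<0$, (6.6) gives $b\lesssim\mathcal E=O(e^{-3\beta t/2})$. This contradicts (6.9) and **proves (b)**.

From now on $\gamma>0$. By (6.3) and (6.7), $b=O(e^{-\beta_1t})$ for every $\beta_1<\min\{\gamma,2\beta\}$. So (6.9) forces $\gamma\le\beta$. Then $e^{\gamma t}\varepsilon F$ is integrable, and
$$b(t)=\ell e^{-\gamma t}+O(e^{-3\beta t/2})$$
for some $\ell\ge0$. By (6.9) again, $\ell>0$.

**Step 4: convergence in $L^2$.** Define on $L^2(\Omega)$
$$Kh=\mathcal Gh+\sum_{i,j}(M^{-1})_{ij}\langle h,G^j\rangle G^i .$$
By (6.1) and (6.2),
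$$u=Kf+O_{L^2}(\varepsilon F),\qquad K\Phi=\Phi/\gamma .$$

The operator $K$ is compact, self-adjoint and nonnegative. The matrix $M$ is positive definite with nonpositive off-diagonal entries, so $M^{-1}$ has nonnegative entries. Hence $K$ has a positive integral kernel. By the Perron–Frobenius–Jentzsch theorem, its top eigenvalue is simple and has a positive eigenfunction. Since $\Phi>0$, that eigenvalue is $1/\gamma$. Therefore $0\le K\le1/\gamma_2$ on $\Phi^\perp$, for some $\gamma_2>\gamma$.

Let $\perp$ denote projection onto $\Phi^\perp$. Then
$$\begin{aligned}\tfrac12\tfrac d{dt}\|u^\perp\|_2^2&=-\langle Kf^\perp,f^\perp\rangle+O(\varepsilon F^2)\\&\le-\gamma_2\|Kf^\perp\|_2^2+C\varepsilon F^2\le-\gamma_2\|u^\perp\|_2^2+C\varepsilon F^2 .\end{aligned}$$
By (6.7) and $\beta\ge\gamma$, we have $\int_t^\infty\varepsilon F^2=O(e^{-5\gamma t/2})$. Together with Step 3, this gives, for some $\kappa\in(0,\gamma)$,
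$$\|e^{\gamma t}u(t)-\ell\Phi\|_2=O(e^{-\kappa t}).\tag{6.10}$$
Now (6.8) gives $\mathcal E=O(e^{-2\gamma t})$. By (6.4) and Lemma 7,
$$|\xi-q|=O(e^{-2\gamma t}),\qquad\varepsilon+F_*=O(e^{-\gamma t}).\tag{6.11}$$

**Step 5: the scales and the profile.** Put
$$\hat a=e^{\gamma t}a-\ell\nu,\qquad h=e^{\gamma t}\mathcal Gf-\ell\gamma\mathcal G\Phi .$$
By (6.11), $\hat a$ is bounded, and $h$ is bounded in $C^{1/2}(\overline\Omega)$. By (6.1), (6.2) and (6.10),
$$\Big\|h+\sum_j\hat a_jG^j\Big\|_2\lesssim e^{-\kappa t}.$$
Restricting to $B(q_j,\rho)$ gives $|\hat a_j|\rho^{1/2}\lesssim e^{-\kappa t}+\rho^{3/2}$. With $\rho=e^{-2\kappa t/3}$, we obtain $|\hat a|\lesssim e^{-2\kappa t/3}$. Since $a_j=c_*\mu_j^{1/2}$, this proves (1.2) after decreasing $\kappa$.

It also follows that $\|h\|_2$ decays exponentially. So does $\|h\|_\infty\lesssim\|h\|_2^{1/4}\|h\|_{C^{1/2}}^{3/4}$. After decreasing $\kappa$ again, (3.2) and (6.2) give, uniformly in $\Omega$,
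$$v=\sum_ja_j(H-H_\gamma)(\cdot,q_j)+O(e^{-(\gamma+\kappa)t}).$$
By (2.2) and (6.11), $\mathcal U=\sum_j(U_j-a_jH(\cdot,q_j))+O(e^{-3\gamma t})$ uniformly. Adding these two expansions proves (1.3). ∎

## 7. Proof of Theorem 1

Work in a coercive setting (A) centred at $q$. Fix a small $\eta>0$, and let
$$\mathcal D=\{(\alpha,\zeta)\in\mathbb R^k\times\mathbb R^{3k}:\ |\alpha|\le\eta,\ |\zeta-q|\le r_0/8\}.$$
For $(\alpha,\zeta)\in\mathcal D$, solve (1.1) with the smooth positive datum
$$u_0=\sum_j(1+\alpha_j)PU_{\eta^4,\zeta_j}.$$
By (M), $u_0\in\mathcal N$ with $\sigma(0)\lesssim\eta$. Its parameters differ from $(\eta^4,\zeta_j)$ by $O(\eta^5)$.

To first order, this change of parameters adds a combination of the $Z_l$ to $T_ju_0$, and these are orthogonal to $Y$. Also, the energy of $(1+\alpha_j)W$ on $\mathbb R^3$ is $E_0-6E_0\alpha_j^2+O(\eta^3)$. By (2.3), the boundary and interaction terms in the energy are $O(\eta^4)$. Therefore
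$$p(0)=\langle W,Y\rangle\alpha+O(\eta^2),\qquad\mathcal E(0)=-6E_0|\alpha|^2+O(\eta^3).\tag{7.1}$$

Let $\tau=\tau(\alpha,\zeta)$ be the first time at which $E(u)\le kE_0-E_0\eta^2$, with $\tau=\infty$ if there is no such time. Apply Lemma 4 with $C\eta$ in place of $\eta$. Up to and including time $\tau$, and as long as it exists, the solution lies in $\mathcal N$ and satisfies
$$|\xi(t)-\zeta|\lesssim\eta^2.\tag{7.2}$$
By Lemma 6, the solution is global if $\tau=\infty$.

In $\mathcal N$ we have $F\gtrsim|a|>0$, so the energy is strictly decreasing. By continuous dependence, $\tau_n=\min\{\tau,n\}$ is therefore continuous on $\mathcal D$ for each $n\in\mathbb N$. So is the map
$$\Psi_n(\alpha,\zeta)=\big(p(\tau_n),\ \xi(\tau_n)-q\big)\in\mathbb R^k\times\mathbb R^{3k}.$$

On $\partial\mathcal D$ there are two cases.

* If $|\alpha|=\eta$, then (7.1) gives $\tau=0$ and $p(0)\cdot\alpha>0$.
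* If $|\zeta-q|=r_0/8$, then (7.2) gives $(\xi(\tau_n)-q)\cdot(\zeta-q)>0$.

Thus the linear homotopy from $\Psi_n$ to the map $(\alpha,\zeta)\mapsto(\alpha,\zeta-q)$ has no zero on $\partial\mathcal D$. By Brouwer degree, $\Psi_n$ has a zero $(\alpha^n,\zeta^n)$.

Let $u_n$ be the corresponding solution. Since $p(\tau_n)=0$, the coercive form of (3.6) gives $\mathcal E_n(\tau_n)\ge c\sigma_n(\tau_n)^2>0$. Hence $\tau_n=n$, $\xi^n(n)=q$, and $\mathcal E_n>0$ on $[0,n]$. For $0\le t\le n$,
$$\sigma_n(n)^2+\int_t^nF_n^2\lesssim\mathcal E_n(t)\lesssim\sigma_n(t)^2 .$$
By (4.3), it follows that
$$|\xi^n(t)-q|\lesssim\sigma_n(t)^2.\tag{7.3}$$

Pass to a subsequence with $(\alpha^n,\zeta^n)\to(\alpha,\zeta)\in\mathcal D$, and let $u$ be the solution with the limiting datum. By continuous dependence, $E(u(t))\ge kE_0$ on its whole existence interval. Thus $\tau=\infty$, so $u$ is global and stays in $\mathcal N$. Letting $n\to\infty$ in (7.3) gives $|\xi(t)-q|\lesssim\sigma(t)^2$ for all $t$.

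Finally, $\int_0^\infty F^2<\infty$ and $\sigma\lesssim F$. Hence $\sigma\to0$ and $\xi\to q$ along a sequence of times. Theorem 2(a) completes the proof. ∎

## 8. Proof of Theorem 3

We use two classical results.

*Global compactness* [18, 3]. Let $0\le u_n\in H_0^1(\Omega)$ satisfy $E(u_n)\to E_\infty$ and $\Delta u_n+u_n^5\to0$ in $H^{-1}$. Then, along a subsequence,
$$u_n=u_\infty+\sum_{j=1}^mPU_{\mu_j^n,\xi_j^n}+o(1)\quad\text{in }H_0^1 .$$
Here $m\ge0$, $u_\infty\ge0$ is a steady state, $\mu_j^n/\operatorname{dist}(\xi_j^n,\partial\Omega)\to0$, and $E_\infty=E(u_\infty)+mE_0$.

*Uniform smoothing* [4, Theorem 1]. For data in a compact subset of $L^6(\Omega)$, there are $T,C>0$ such that the solutions satisfy $\|u(s)\|_\infty\le Cs^{-1/4}$ for $0<s\le T$.

Let $u$ be as in Theorem 3, and let $E_\infty\in[0,2E_0)$ be its limit energy. Since $\int_0^\infty\|u_t\|_2^2<\infty$, there are times $t_n\uparrow\infty$ with
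$$t_{n+1}-t_n\to0,\qquad\|u_t(t_n)\|_2\to0 .$$
If $\{u(t_n)\}$ were precompact in $H_0^1$, uniform smoothing would make $u$ bounded. So some subsequence has a decomposition with $m\ge1$. By Sobolev's inequality, every nonzero steady state has energy at least $E_0$. Since $E_\infty<2E_0$, we conclude that $m=1$, $u_\infty=0$ and $E_\infty=E_0$.

Now use setting (B), whose constants are uniform up to the boundary. Along this subsequence, (M) gives $u(t_n)\in\mathcal N$ and $\sigma(t_n)\to0$. Since $E(u(t))\ge E_0$ for all $t$, Lemma 4 gives, for all large $n$ and all $t\ge t_n$,
$$u(t)\in\mathcal N,\qquad\sigma(t)\lesssim\sigma(t_n),\qquad|\xi(t)-\xi(t_n)|\lesssim\sigma(t_n)^2\operatorname{dist}(\xi(t_n),\partial\Omega).$$
Fixing one large $n$ shows that $\xi(t)$ stays in a compact subset of $\Omega$. Letting $n\to\infty$ shows that $\sigma(t)\to0$ and that $\xi(t)$ converges to some $q\in\Omega$. Thus $u$ bubbles at $q$. Since $\gamma(q)>0$ for $k=1$, Theorem 2(a) applies. The limit of $e^{-\gamma(q)t}\|u(t)\|_\infty$ follows from (1.2)–(1.3). ∎
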